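\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
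\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ss}{SS}

\begin{document}

\baselineskip=15pt

\title[Geometric Langlands over a Klein bottle]{The geometric Langlands
equivalence for real vector bundles over a Klein bottle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14D24, 14H60; Secondary 14P99}

\keywords{Real vector bundle, Klein bottle, Betti geometric Langlands
conjecture, affine Hecke category}


\begin{abstract}
We prove the real Betti geometric Langlands equivalence, conjectured by
Ben-Zvi and Nadler, for vector bundles of every rank over a real curve of
genus one without real points. It identifies nilpotent sheaves on the real
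analytic stack of real vector bundles with nilpotent ind-coherent sheaves
on the stack of local systems on the underlying Klein bottle.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected real curve of
genus one with $X(\R)=\emptyset$. Its closed points form a nonorientable
surface $S$, the quotient of $X(\C)$ by complex conjugation, and $X$ is
accordingly called a \textit{Klein bottle}.

Vector bundles over a complex elliptic curve were classified by Atiyah
\cite{At2}. Bhosle and Biswas \cite{BB} classified the stable real vector
bundles over $X$, and real curves of higher genus were taken up in
\cite{BHH}. A classification lists the points of the stack $\Bun_n$ of all
real vector bundles of rank $n$. It does not say how the stable, the
strictly semistable and the unstable bundles are attached to one another.
That information is carried by the sheaves on $\Bun_n$.

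Over a complex curve such sheaves are described by the geometric Langlands
equivalence, which is now a theorem \cite{GR}. Ben-Zvi and Nadler
\cite{BN} conjectured that its Betti form holds also for real curves, with
local systems on $S$ on the other side. The proof in \cite{GR} passes
through algebraic $D$--modules, so it does not apply to a real analytic
stack. For the conic without real points, see \cite{Ch}. We know of no
earlier proof of the equivalence for a nonabelian group over a real curve
of positive genus. Here we prove it for $\GL_n$ over every Klein bottle.

A covector of $\Bun_n$ at a bundle $E$ is an endomorphism of $E$. Let
$\Shv_\cN(\Bun_n)$ be the category of complexes of sheaves of complex
vector spaces whose singular support consists of nilpotent endomorphisms.
Put $G=\GL_n(\C)$, and let
$$
\Loc_n\,=\,\{(\alpha,\beta)\in G\times G\,\mid\,
\alpha\beta\alpha^{-1}\beta=1\}/G
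$$
be the derived stack of local systems of rank $n$ on $S$. Its singular
codirections at $(\alpha,\beta)$, in the sense of \cite{AG}, are the
matrices $\theta$ with $\Ad_\beta\theta=\theta$ and
$\Ad_\alpha\theta=-\theta$. Let $\IndCoh_\cN(\Loc_n)$ consist of the
ind-coherent sheaves whose singular support contains only nilpotent
$\theta$. We prove the following, for all $n\geq 1$.
\begin{itemize}
\item There is an equivalence
$$
\Shv_\cN(\Bun_n)\,\simeq\,\IndCoh_\cN(\Loc_n)\, .
$$
It takes the Hecke functor of a representation $V$ of $G$, at a base point
of $S$, to the tensor product with the tautological bundle defined by $V$
(see Theorem \ref{main}).

\item Both categories are the trace of complex conjugation on the
universal affine Hecke category (see Proposition \ref{spectral} and
Theorem \ref{main}).

\item The category $\Shv_\cN(\Bun_n)$ does not depend on the modulus of
$X$. It is compactly generated by Hecke transforms of sheaves that vanish
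outside the semistable bundles of degree zero (see Corollary \ref{last}).
\end{itemize}

For $n=1$ this can be read off from \cite[Corollary 3.3]{BB}. The
components of $\Bun_1$ are indexed by $\Z$, and each is a circle of line
bundles with automorphism group $\R^*$. So each has fundamental group
$\Z\oplus\Z/2\Z=H_1(S,\Z)$.

The proof starts from the fact that a real vector bundle over $X$ is an
antilinear $q$--difference equation. This is the real form of Looijenga's
uniformization; see \cite{BG}. The plan of treating genus one through the
trace of the affine Hecke category is due to Ben-Zvi and Nadler. It was
developed for complex curves in \cite{BNP}, \cite{LN}, \cite{LNY} and
\cite{NY2}. Our main inputs are the local equivalence of Dhillon and
Taylor \cite{DT1}, \cite{DT2} and the spectral trace formula of
\cite{BCHN}. What remains is to compare the trace with sheaves on
$\Bun_n$. We do this with convergent meromorphic equations. They play the
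role of the local shtukas of \cite{Zh}, and their strata resemble the
charts of \cite{FS}. We prove full faithfulness directly only for
semistable bundles of degree zero. Hecke functors then carry it to the
whole category.

In Section \ref{sec2} we describe bundles by matrices and prove some
estimates for singular supports. In Section \ref{sec3} we find normal
forms for polystable bundles. The trace is computed in Section \ref{sec4},
and it is mapped to sheaves on $\Bun_n$ in Section \ref{sec5}. In Section
\ref{sec6} we show that the image detects every nilpotent sheaf. Section
\ref{sec7} treats degree zero and concludes the proof.

We match the Hecke functors at one point of $S$, and do not discuss their
monodromy as the point moves. Proposition \ref{generation} uses that every
nilpotent matrix is a Richardson element, so the proof does not cover
general reductive groups.

\section{Preliminaries}\label{sec2}

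\subsection{Bundles and matrices}

There is a $\tau>0$ such that $X(\C)=\C/(\Z+\sqrt{-1}\tau\Z)$, with
conjugation $z\mapsto\overline z+1/2$ \cite[Theorem 2.2]{BB}. Put
$w=\exp(-2\pi z/\tau)$ and $q=\exp(-\pi/\tau)$. Then $S$ is the quotient
of $\C^*$ by $w\mapsto q\overline w$. Let ${\mathcal A}$ be the ring of
germs of holomorphic functions on a punctured disc around $0$, and set
$$
\vp\Big(\sum a_kw^k\Big)\,=\,\sum \overline{a_k}\,q^kw^k\, .
$$
A matrix $g\in\GL_n({\mathcal A})$ defines the real vector bundle $E_g$
whose sections are the solutions of $s=g\vp(s)$. Holomorphic bundles on an
annulus are trivial, locally also in families. Hence
$$
\Bun\,:=\,\Bun_n\,=\,\GL_n({\mathcal A})/_\vp\GL_n({\mathcal A})\, ,
$$
where $/_\vp$ denotes the quotient by the action
$g\mapsto hg\vp(h)^{-1}$.

We give a closed point degree one, so our degrees are half of those in
\cite{BB}. The degree of $E_g$ is then the winding number of $\det g$.
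The spaces $\End(E_g)$ and $\Ext^1(E_g,E_g)$ are the kernel and the
cokernel of $1-\Ad_g\vp$ on matrices over $\mathcal A$. Serre duality
between them is
\begin{equation}\label{pair}
\langle\theta,a\rangle\,=\,{\rm Re}\ {\rm res}_0\,\tr(\theta a)\,
\frac{dw}{w}\, .
\end{equation}
Every bundle is a direct sum of semistable ones \cite[Lemma 4.1]{BB}.

For $\nu\in{\mathbb Q}^n$, let $M\subset\GL_n$ be the centralizer of
$\nu$. Let $N^+$ and $N^-$ be the unipotent groups with entries in the
positions $(i,j)$ with $\nu_i>\nu_j$ and $\nu_i<\nu_j$ respectively, and
put $Q=MN^-$. Let $\Bun_M^\nu$ be the stack of $M$--bundles whose blocks
are semistable, with the slopes given by $\nu$. Let $\Bun^\nu_Q$ be its
inverse image in the stack of $Q$--bundles. It classifies filtered bundles
with semistable quotients of increasing slopes. We have maps
$$
\Bun_M^\nu\,\stackrel{\mathsf q}{\longleftarrow}\,\Bun^\nu_Q\,
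\stackrel{\mathsf p}{\longrightarrow}\,\Bun\, .
$$
If $E'$ and $E''$ are semistable and $E'$ has the smaller slope, then
$\Hom(E'',E')$ and $\Ext^1(E',E'')$ vanish. So $\mathsf p$ is a
submersion, and $\mathsf q$ is an iterated affine bundle. Over a small
chart $W_0$ of $\Bun^\nu_M$ it has the form $W_0\times W_+$, where $W_+$
is a vector space whose origin is the split filtration. Rescaling the
blocks gives an action of $\R_{>0}$ on $W_+$, linear with positive
integral weights in suitable coordinates. This action does not change the
underlying bundle.

\subsection{Sheaves}

Sheaves are unbounded complexes with no finiteness conditions, and they
form stable $\infty$--categories. Quotients by infinite dimensional groups
are taken as condensed stacks, a family of germs being locally convergent
on a fixed disc. We use the six functors of \cite{HM}. Call a stack
\textit{small} if it is locally a closed substack of one having a
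submersive atlas by manifolds. The functors $f_!$ and $f^!$ will be needed
only for maps of small stacks. Pullback along a locally trivial fibration
with contractible fibers is fully faithful. So is pullback along the
quotient map for a contractible group.

For singular supports $\Ss$ we refer to \cite{KS}, and to \cite{RS} for
unbounded complexes. A sheaf is locally constant along a flow if and only
if its singular support annihilates the generating vector field. A closed
condition on singular support is preserved by limits and colimits. In
particular, the inclusion of $\Shv_\cN(\Bun)$ in $\Shv(\Bun)$ has a left
adjoint. Whenever covectors are matrices, a sheaf is called
\textit{nilpotent} if its singular support consists of nilpotent matrices.

\begin{lemma}\label{hyp}
Let $W_0$ be a manifold. Let $\R_{>0}$ act diagonally on real vector
spaces $W_+$ and $W_-$, with positive and negative weights respectively.
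Let $F$ be a sheaf on an invariant neighborhood of $W_0$ in
$W_0\times W_-\times W_+$ that is locally constant on the orbits. Let $i$
be the inclusion of $W_0\times W_+$, and $\pr$ the projection to $W_0$.
If $(y;\eta)\in\Ss(\pr_*i^!F)$, then $(y,0,0;\eta,0,0)\in\Ss(F)$.
\end{lemma}

\begin{proof}
Work locally on $W_0$, and put
$D=\{|a_-|\leq\epsilon,\ |a_+|<\epsilon\}$. On the locus $a_-\neq 0$ the
action is free and proper. Each orbit there meets $D$ in a half-open
interval or not at all, and such a set has no cohomology with compact
supports. So the part of $D$ where $a_-\neq0$ contributes nothing to
$\pr_*\Gamma_DF$. As $i^!F$ is locally constant on the orbits, we get
$\pr_*i^!F\cong\pr_*\Gamma_DF$.

The generating vector field pairs to zero with $\Ss(F)$. It pairs
positively with every nonzero covector in $\Ss(\C_D)$. By
\cite[Propositions 5.4.4 and 5.4.14]{KS}, at some point of $\overline D$
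above $y$ we have $(\eta,0,0)=\xi-\zeta$, with $\xi\in\Ss(F)$ and
$\zeta\in\Ss(\C_D)$. Pairing with the vector field gives $\zeta=0$. Now
let $\epsilon$ tend to zero.
\end{proof}

For a sheaf $F$ on $\Bun$, put $F_\nu={\mathsf q}_*{\mathsf p}^!F$. By the
contraction of $W_+$, this is the pullback of $F$ along the direct sum map
$\Bun_M^\nu\to\Bun$, up to a shift and an orientation sheaf.

\begin{lemma}\label{strata}
Let $F$ be a sheaf on $\Bun$.
\begin{enumerate}
\item If $F$ is nilpotent, then so is every $F_\nu$.
\item If $F$ is nilpotent on the semistable locus, and its stalks at
unstable bundles vanish, then $F$ is nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is the case $W_-=0$ of Lemma \ref{hyp}.

For the second, suppose that $\Ss(F)$ contains a non-nilpotent
$\theta\in\End(E)$. Choose $E$ with minimal Harder--Narasimhan polygon.
Then $E$ is unstable, and it is a point $(y,0)$ of a chart
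$W_0\times W_+$ as above. The endomorphism $\theta$ is block triangular.
Its block diagonal part is its $W_0$--component $\eta$, which is therefore
not nilpotent.

The bundle at $(y,x)$ degenerates to $E$, so its polygon is at most that
of $E$. If the polygons are equal, then its subbundle of maximal slope
maps isomorphically to the last quotient of the given filtration. By
induction the filtration splits, so $x=0$. Hence $\Ss(F)$ is nilpotent at
$(y,x)$ for $x\neq0$.

Let $\Sigma\subset W_+$ be the unit sphere. On the chart, $F$ is the
direct image of $F|_{W_0\times\Sigma}\boxtimes\C_{(0,\infty)}$ under the
proper smooth map $(y,s,t)\mapsto(y,t\cdot s)$, where $t\in\R$. At $t=0$
the pullback of $\theta$ has no $\Sigma$--component. By
\cite[Proposition 5.4.4]{KS}, there is an $s\in\Sigma$ such that
$(y,t\cdot s;\eta,0)\in\Ss(F)$ for all $t>0$. These covectors are
nilpotent, hence so is their limit at $t=0$. Thus $\eta$ is nilpotent, a
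contradiction.
\end{proof}

For $V\in\Rep(G)$, let $S_V$ be the corresponding Satake sheaf. Modifying
bundles at the image in $S$ of a real number $z>0$, with kernel $S_V$,
turns a sheaf on $\Bun$ into one on $\Bun\times\R_{>0}$. The next lemma
and its proof are adapted from \cite{NY1}.

\begin{lemma}\label{lisse}
The Hecke transform of a nilpotent sheaf $F$ has the form
$H_V(F)\boxtimes\C$, with $H_V(F)$ nilpotent.
\end{lemma}

\begin{proof}
By taking compositions and summands, we may assume that $V$ is the
standard representation or its dual. The stack of elementary modifications
$(E',E,z)$ is then submersive over $E'$ and proper over $(E,z)$. So if
$(\theta,\zeta)$ is in the singular support of the transform, its pullback
equals that of a nilpotent $\theta'\in\End(E')$. Deformations that are
trivial near $z$ show that $\theta=\theta'$ away from $z$. Hence $\theta$
is nilpotent. Moving $z$ shows that $\zeta$ is a multiple of the real part
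of an eigenvalue of $\theta$ at $z$. Hence $\zeta=0$.
\end{proof}

Thus $\Rep(G)$ acts on $\Shv_\cN(\Bun)$ by the functors $H_V$. These are
the Hecke functors at the base point $w=1$.

\section{Semistable bundles and homogeneous matrices}\label{sec3}

We need a real version of a criterion of Weil and Atiyah \cite{At1}.

\begin{lemma}\label{conn}
The bundle $E_g$ is semistable of slope $\mu$ if and only if there is an
operator $\nabla=w\partial_w+a$, with $a$ a matrix over $\mathcal A$, such
that
\begin{equation}\label{nabla}
\nabla\circ g\vp\,=\,g\vp\circ(\nabla+\mu)\, .
\end{equation}
Equivalently, the class of $wg'g^{-1}-\mu$ in $\Ext^1(E_g,E_g)$ is zero.
\end{lemma}

\begin{proof}
Eqn. \eqref{nabla} says that $wg'g^{-1}-\mu=\Ad_g\vp(a)-a$. If it holds,
pairing with the identity shows that the slope is $\mu$. Moreover,
$\nabla$ induces a homomorphism from the subbundle of maximal slope to the
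quotient by it, and this must vanish. So that subbundle inherits $\nabla$,
and it also has slope $\mu$.

Conversely, let $E_g$ be semistable of slope $\mu$. We show that
$wg'g^{-1}-\mu$ pairs to zero with every $\theta\in\End(E_g)$. If $\theta$
is nilpotent, take a frame adapted to the kernels of its powers. Then $g$
is block triangular and $\theta$ is strictly so, and the trace in eqn.
\eqref{pair} vanishes. If $\theta$ is semisimple, take a frame in which it
is diagonal. Each eigenvalue $c$, taken together with $\overline c$,
defines a direct summand $E'$ of $E_g$. It contributes
${\rm Re}(c)(\deg E'-\mu\,{\rm rank}\,E')=0$ to the pairing.
\end{proof}

Let $LG$ be the group of invertible matrices of meromorphic germs at $0$.
Let $K_0\subset LG$ be the subgroup of holomorphic germs invertible at
$0$, and let $I\subset K_0$ be the Iwahori subgroup. Let $\widetilde W$ be
the group of monomial matrices whose entries are powers of $w$. A vector
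$e\in\R^n$ grades matrices: the monomial $w^k$ in position $(i,j)$ has
\textit{weight} $k+e_i-e_j$.

\begin{definition}\label{datum}
{\rm A} graded datum {\rm is a triple $(e,\nu,b)$, with
$e\in\R^n$, $\nu\in{\mathbb Q}^n$ and $b\in\widetilde W$, such that
\begin{enumerate}
\item $e_1\geq\cdots\geq e_n\geq e_1-1$;
\item $e_i-e_j\notin\Z$ whenever $\nu_i\neq\nu_j$;
\item $b$ is block diagonal for $M$, and its block of slope $\nu_i$ is
homogeneous of weight $\nu_i$.
\end{enumerate}}
\end{definition}

Fix a graded datum. Let $K\supset I$ be the group of units of the algebra
of matrices of weight $\geq0$. Let $L\subset K$ be the subgroup of weight
zero. It is a product of general linear groups, normalized by $b$, and it
is block diagonal by (2). Let $K_M$ and $K_\pm$ be the groups of elements
of $K$ with values in $M$ and in $N^\pm$. Put
$$
Y\,=\,Lb/_\vp L\, ,\qquad \cS\,=\,K_Mb/_\vp K_M\, .
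$$
Taking leading terms defines a map $r:\cS\to Y$.

Let ${\mathfrak m}_\delta$ be the space of block diagonal matrices of
weight $\delta$. For $y\in Lb$, the operator $\Ad_y\vp$ preserves each
${\mathfrak m}_\delta$. There it and its inverse have norms $O(q^\delta)$
and $O(q^{-\delta})$, locally uniformly in $y$. So the endomorphisms and
the first order deformations of the $M$--bundle $E_y$ are the finite sums,
over $\delta$, of the kernels and the cokernels of $1-\Ad_y\vp$ on
${\mathfrak m}_\delta$. Call $y$ \textit{non-resonant} if these vanish for
all $\delta\neq0$. Such $y$ form an open substack $Y^\circ\subset Y$.

\begin{proposition}\label{normal}
With this notation:
\begin{enumerate}
\item For $g\in K_Mb$, the $M$--bundle $E_g$ lies in $\Bun^\nu_M$.
\item Every direct sum of stable bundles is $E_y$, for some graded datum
and some non-resonant $y$. If all summands have degree zero, the datum can
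be taken to be $(0,0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $y\in Lb$, apply Lemma \ref{conn} to each block, with
$\nabla=w\partial_w+e$. For general $g$, the flow
\begin{equation}\label{flow}
g(w)\,\longmapsto\,\lambda^{-\nu}\lambda^{e}g(\lambda w)\lambda^{-e}\, ,
\qquad\lambda>0\, ,
\end{equation}
preserves semistability of the blocks. It takes $g$ to its leading term as
$\lambda\to0$. Since semistability is open, (1) follows.

Let $E_g$ be stable of slope $\mu$, and take $\nabla$ as in Lemma
\ref{conn}. Its monodromy $m=\exp(2\pi\sqrt{-1}\nabla)$ satisfies
$m\circ g\vp=g\vp\circ m^{-1}\exp(-2\pi\sqrt{-1}\mu)$. Write
$m=m_0\exp(2\pi\sqrt{-1}\theta)$, where the two factors commute, $m_0$ is
semisimple with eigenvalues of modulus one, and $\sqrt{-1}\theta$ has real
eigenvalues. This decomposition is unique, so $\theta$ commutes with
$\nabla$ and with the antilinear operator $g\vp$. Replace $\nabla$ by
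$\nabla-\theta$. There is now a frame of eigenvectors of $\nabla$ with
real eigenvalues $e_i$. In this frame $g$ is homogeneous of weight $\mu$.
If $\mu=0$, the classes of the $e_i$ modulo $\Z$ decompose $E_g$. So there
is only one class, and we may take $e=0$.

For a sum of stable bundles, take the sum $y$ of these presentations,
using the same one for isomorphic summands. An endomorphism of nonzero
weight of a stable summand is nilpotent, hence zero. There are no
homomorphisms between distinct stable bundles of equal slope. So $y$ is
non-resonant. Adding a generic constant to $e$ on each block gives
condition (2) of Definition \ref{datum}. A change of frame by
$\widetilde W$ gives condition (1). A nonzero term of $\det y$ provides
$b$.
\end{proof}

\section{The trace of conjugation on the affine Hecke category}\label{sec4}

\subsection{The affine Hecke category}

Let $T\subset B\subset G$ be the diagonal torus and a Borel subgroup. Let
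$I^0$ be the prounipotent radical of $I$, and put $U=T_{>0}I^0$, where
$T_{>0}$ consists of the positive diagonal matrices. The group $U$ is
contractible, and the bounded parts of $U\backslash LG$ are compact. Let
$\cH$ be the category of sheaves on $U\backslash LG$ that are locally
constant on the $I$--orbits. It is understood as the colimit over bounded
parts, and it is monoidal under convolution. Up to a shift in the
convolution, this is the universal monodromic affine Hecke category of
\cite{DT2}. The standard objects $\Delta_x$, $x\in\widetilde W$, are
compact generators. Write $\nabla_x$ for the costandard objects. Let
$\cH_f\subset\cH$ consist of the sheaves supported on $K_0$.

We recall Gaitsgory's central sheaves \cite{Ga} in a form suited to us.
Put $C_l=\{0\leq z_1\leq\cdots\leq z_l\}$. Over $C_l$, let $LG_l$ consist
of the matrices that are meromorphic near the disc $|w|\leq z_l$, and
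holomorphic and invertible there away from $0,z_1,\ldots,z_l$. Let $U_l$
consist of those that are holomorphic and invertible on the whole disc,
with germ in $U$. Put $\Hk_l=U_l\backslash LG_l/U_l$.

Given a sheaf $A$ on $\Hk_{l-1}$, define $h_V(A)$ on $\Hk_l$ as follows.
Over $z_l>0$, convolve $A$ on the left with $S_V$ placed at $z_l$. Then
take the direct image under the open inclusion of this locus. For
$A\in\cH$, the restriction $h_V(A)|_0$ is the sheaf of nearby cycles
$Z_V*A$. The functor $h_V$ commutes with convolution by $\cH$ on both
sides, which makes $Z_V$ central. The sheaves obtained from $\cH$ in this
way are weakly constructible for fixed stratifications. So on them $h_V$
commutes with colimits.

Restricting to $z_1=z_2$ and to $z_1=0$ gives maps
\begin{equation}\label{fusion}
Z_{V'\otimes V}*A\,\longleftarrow\,h_{V'}h_V(A)|_0\,\longrightarrow\,
Z_{V'}*Z_V*A\, .
\end{equation}
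Both are isomorphisms, and they give the monoidal structure of
$V\mapsto Z_V$. To see this, form the twisted product of $h_{V'}(1)$ and
$h_V(A)$ over the quadrant $z_1,z_2\geq0$. The cohomology of each factor
on a small closed ball is constant for small $z_i\geq0$. By the K\"unneth
formula the same holds for the product. So the restriction of the product
to the triangle $C_2$, or to one of its sides, is the direct image from
the complement of the origin. Its proper direct image to $\Hk_2$ is
therefore $h_{V'}h_V(A)$, and the assertion follows. For $A=1$, exchanging
the two factors over the quadrant shows also that the central braiding of
$Z_V$ with $Z_{V'}$ is the fusion braiding. This is the argument of
\cite{Ga}.

Put $\St=B/B\times_{G/G}B/B$ and $R=\cO(T)$. We use the following results.

\begin{theorem}[\cite{DT1}, \cite{DT2}, \cite{T1}, \cite{T2}]\label{DT}
The category $\cH$ is rigid, and the following hold.
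\begin{enumerate}
\item There is an $R\otimes R$--linear monoidal equivalence
$\cH\simeq\IndCoh(\St)$. It takes $Z_V$ to the bundle $V\otimes\cO$ on the
diagonal.

\item Let $\Xi\in\cH_f$ be the big tilting sheaf. The Whittaker functional
${\mathbb V}=\Hom(\Xi,-)$ makes $\QCoh(T)$ a module over $\cH_f$. Put
$\cH_\chi=\cH\otimes_{\cH_f}\QCoh(T)$. The projection $\cH\to\cH_\chi$ has
a left adjoint, with comonad $-*\Xi$. There is an equivalence
$\cH_\chi\simeq\QCoh(B/B)$, under which $\nabla_\lambda$ acts as
$\cO(\lambda)$ for dominant $\lambda$. The central sheaves, with their
monodromy, give a monoidal equivalence
$\QCoh(G/G)\simeq\End_\cH(\cH_\chi)$. The equivalence in (1) takes a
compact object to the kernel of its action on $\cH_\chi$.

\item Convolution with a tilting sheaf is exact, and $Z_V*\Xi$ is tilting.
The functor $\mathbb V$ is a monoidal equivalence from the tilting objects
of $\cH_f$ to Soergel bimodules over $R$.
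\end{enumerate}
\end{theorem}

Here $\cO(\lambda)$ is ample for strictly dominant $\lambda$.

\subsection{The trace}

Let $\cT$ be the trace of $\vp$ on $\cH$. It is the colimit of the cyclic
bar construction $\cH^{\otimes(m+1)}$, whose first two faces are
$$
d_1(A\otimes A')\,=\,A*A'\, ,\qquad d_0(A\otimes A')\,=\,A'*\vp(A)\, .
$$
Let $\ch:\cH\to\cT$ be the canonical functor. A superscript $R$ on a
functor denotes its right adjoint. Since $\cH$ is rigid, $\ch$ preserves
compact objects, and
\begin{equation}\label{monad}
\ch^R\ch\,\cong\,d_0d_1^R\, ;
\end{equation}
see \cite{BNP} and \cite[\S~7]{Zh}. The central object $Z_V$ induces an
endofunctor of $\cT$, also written $Z_V$, with $Z_V\ch(A)=\ch(Z_V*A)$.

\begin{proposition}\label{spectral}
There is an equivalence $\cT\simeq\IndCoh_\cN(\Loc_n)$ that takes $Z_V$ to
the tensor product with $V$.
\end{proposition}

\begin{proof}
The dilations of $w$ form a contractible group, and objects of $\cH$ are
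locally constant along its orbits. So $\vp$ acts on $\cH$ as complex
conjugation $c$ does. Let $\iota$ be induced by inversion in $B$ and $G$.
We first show that $c\cong\iota$ as monoidal functors.

The monoidal functor $\mathbb V$ is given by vanishing cycles for a
generic character, which we take with real coefficients. So $c$ acts on
$\cH_\chi$ and on $\End_\cH(\cH_\chi)$. It fixes every $S_V$, hence acts
on $\Rep(G)$ by a tensor functor isomorphic to the identity. It preserves
the above construction of $Z_V$. It inverts the monodromy, because it
reverses the orientation of the disc. The sheaves $V\otimes\cO$ generate
$\QCoh(G/G)$ and have no higher extensions. The morphisms between them are
generated by those of $\Rep(G)$ and by the tautological automorphisms.
Therefore $c\cong\iota$ on $\QCoh(G/G)$.

Consequently $\iota c$ is a $\QCoh(G/G)$--linear autoequivalence of
$\QCoh(B/B)$. It fixes every $\cO(\lambda)$. Its kernel is thus a coherent
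sheaf on $\St$, flat over $B/B$ with Hilbert polynomial one. In other
words, it is a line bundle on a section of $\St\to B/B$. Over regular
semisimple elements the section is given by an element of the Weyl group,
which must fix all $\lambda$. So the section is the diagonal. The case
$\lambda=0$ shows that the line bundle is trivial. Theorem \ref{DT}(2) now
gives $c\cong\iota$ on $\cH$.

The $\iota$--twisted loop space of $G/G$ is $\Loc_n$. By
\cite[\S~3]{BCHN}, the trace of $\iota$ on $\IndCoh(\St)$ is
$\IndCoh_\Lambda(\Loc_n)$. Here $\ch$ is pullback and direct image along
\begin{equation}\label{corr}
\St\,\longleftarrow\,\Loc_n\times_{G/G}B/B\,\longrightarrow\,\Loc_n\, ,
\end{equation}
and $\Lambda$ is the transform of all singular codirections of $\St$. So
$(\alpha,\beta,\theta)$ lies in $\Lambda$ if and only if $\theta$ is
strictly triangular for some $\beta$--stable flag. As $\theta$ commutes
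with $\beta$, this means that $\theta$ is nilpotent.

Let $|V|$ be the central weight of an irreducible $V$. The fusion braiding
is the usual braiding of $\Rep(G)$ multiplied by $(-1)^{(n-1)|V||V'|}$.
By Theorem \ref{DT}(2), the central structure of $Z_V$ is determined by
its braiding with the $Z_{V'}$. So it is the standard central structure of
$V\otimes\cO$, twisted by the scalar matrix $(-1)^{(n-1)|V|}$. Hence $Z_V$
acts on the trace as $V\otimes t^{|V|}$, where $t$ is the involution
$(\alpha,\beta)\mapsto((-1)^{n-1}\alpha,\beta)$. To remove the twist,
compose the equivalence with $t^d$ on the summand of central weight $d$.
\end{proof}

\subsection{Two sets of generators}

For a parabolic subgroup $P\supset B$, put $\St_P=B/B\times_{P/P}B/B$.

\begin{lemma}\label{finite}
The sheaf $\cO_{\St_P}$ corresponds to an object of $\cH_f$.
\end{lemma}

\begin{proof}
Let $W_P$ be the Weyl group of $P$, and write
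$R_P=R\otimes_{R^{W_P}}R=R_G/J$. Let $\Xi_P$ be the tilting object with
${\mathbb V}(\Xi_P)=R_P$, and let $\mathcal K$ be its kernel. By Theorem
\ref{DT}(2), the kernel of $\Xi=\Xi_G$ is $\cO_{\St}$. Also, for dominant
$\lambda$ and $\mu$,
$$
R\Gamma(\St,\,{\mathcal K}\otimes V\otimes\cO(\lambda,\mu))\,=\,
\Hom(\Delta_{-\lambda}*Z_{V^*}*\Xi,\ \Xi_P*\nabla_\mu)\, .
$$
By Theorem \ref{DT}(3), both arguments on the right are perverse, and
nonzero elements of $R$ act injectively on the second. By Serre's
theorems, $\mathcal K$ has no cohomology in negative degrees, and
$H^0({\mathcal K})$ has no $R$--torsion.

Let $\epsilon:\Xi\to\Xi_P$ correspond to $1\in R_P$. It is killed by $J$.
Over the regular elements of $T$, the ideal of $\St_P$ is generated by
$J$. So $\epsilon$ factors as
$$
\cO_{\St}\,\stackrel{\epsilon_0}{\longrightarrow}\,\cO_{\St_P}\,
\stackrel{a}{\longrightarrow}\,{\mathcal K}\, .
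$$
All three objects are self-dual for convolution. For the tilting ones,
this is because $R$ is a Frobenius extension of $R^{W_P}$. The middle one
is the kernel of $\varpi^*\varpi_*$, where $\varpi:B/B\to P/P$ has trivial
relative dualizing complex. Since
$\varpi_*\cO=\cO\otimes_{R^{W_P}}R$, the endomorphism $u=a^\vee a$ of
$\cO_{\St_P}$ is an element of $R_P$.

By duality, $\epsilon^\vee$ freely generates the $R_P$--module
$\Hom(\Xi_P,\Xi)$. So $\epsilon^\vee\epsilon=u\,\epsilon_0^\vee\epsilon_0$
freely generates the annihilator of $J$ in $R_G$. That annihilator
contains $\epsilon_0^\vee\epsilon_0$, so $u$ is a unit. Hence
$\cO_{\St_P}$ is a summand of $\mathcal K$.
\end{proof}

\begin{proposition}\label{generation}
The objects $Z_V\ch(A)$, with $V\in\Rep(G)$ and $A\in\cH_f$ compact,
generate $\cT$.
\end{proposition}

\begin{proof}
Let ${\mathcal E}_P$ be the direct image on $\Loc_n$ of the structure
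sheaf of the stack of $P$--local systems. By eqn. \eqref{corr} and the
freeness of $\varpi_*\cO$, the object $\ch(\cO_{\St_P})$ is a sum of
copies of ${\mathcal E}_P$. In view of Lemma \ref{finite}, it suffices to
show that the $V\otimes{\mathcal E}_P$ generate.

Write $\Loc_n={\mathcal Z}/G$, where $\mathcal Z$ is the derived fiber of
the map $G\times G\to G$ defining the relation. Since $\cO(G)$ is a sum of
representations, it suffices to show that the pullbacks of the
${\mathcal E}_P$ generate $\IndCoh_\cN({\mathcal Z})$. The ring of
$\mathcal Z$ is a Koszul complex over a regular ring. Thick subcategories
of its coherent complexes are therefore classified by singular support
\cite{LP}. So we must show that every nilpotent $(\alpha,\beta,\theta)$
lies in the singular support of some ${\mathcal E}_P$.

Let $P$ be of the type of the flag $(\ker\theta^i)_i$, and let $\Theta$ be
the space of singular codirections at $(\alpha,\beta)$. The fiber of the
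singular support of ${\mathcal E}_P$ is the support in $\Theta$ of its
$!$--fiber \cite[\S~6]{AG}. By proper base change, this $!$--fiber is the
direct image of a differential graded module on $G/P\times\Theta$ with
coherent cohomology. Resolve the structure sheaf of the scheme of
$P$--reductions by the Koszul complex of its equations. The fiber of the
module at an $(\alpha,\beta)$--stable flag $(F_i)$ is then a Koszul
complex on linear forms. Their common zeros are the $\theta'\in\Theta$
with $\theta'F_i\subset F_{i-1}$ for all $i$. At other flags the fiber is
zero.

For $\theta'=\theta$ these inclusions force $F_i=\ker\theta^i$, and this
flag is stable under $\alpha$ and $\beta$. So the support of the module
has exactly one point above $\theta$. It is therefore finite over a
neighborhood of $\theta$, and the direct image does not vanish at
$\theta$.
\end{proof}

\begin{lemma}\label{HN}
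The category $\cT$ is generated by $\ch(\cH_f)$ together with the objects
$\ch(\Delta_b)$, for the graded data $(e,\nu,b)$ with $\nu\neq0$.
\end{lemma}

\begin{proof}
Let $s$ be a simple reflection. If $\ell(sxs)=\ell(x)$, then the trace
property gives $\ch(\Delta_x)\cong\ch(\Delta_{sxs})$. If
$\ell(sxs)<\ell(x)$, then
$\ch(\Delta_x)\cong\ch(\Delta_{sxs}*\Delta_s*\Delta_s)$, which is
generated by objects $\ch(\Delta_y)$ with $\ell(y)<\ell(x)$.

By \cite[Proposition 2.5]{HN}, a sequence of such steps leads from any $x$
to an element $b$ with the following property. The closed fundamental
alcove contains a generic point $e$ of the affine subspace on which $b$
acts as translation by its Newton vector. Genericity gives condition (2)
of Definition \ref{datum}, so we obtain a graded datum $(e,\nu,b)$. If
$\nu=0$, then $b$ fixes $e$. After conjugating by an element of length
zero, we have $e_1-e_n<1$, and then $b$ is a permutation matrix. The lemma
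follows by induction on the length.
\end{proof}

\section{Meromorphic equations and the comparison functor}\label{sec5}

Put $\Sht_l=LG_l/_\vp U_l$ and $\Sht=\Sht_0=LG/_\vp U$. There are maps
$$
\Hk_l\,\stackrel{p}{\longleftarrow}\,\Sht_l\,
\stackrel{\pi}{\longrightarrow}\,\Bun\times C_l\, ,
$$
where $\pi$ glues by $g$ along a circle slightly larger than $|w|=z_l$.
For $l=0$ we have $\pi(g)=E_g$.

The bounded parts of $\Sht_l$ are small. Indeed, the equation
$s=g\vp(s)$ extends a bundle from a disc containing the singularities to
every larger disc. So, locally on $C_l$, we may use absolutely convergent
series on one fixed closed disc. There $\vp$ is a compact operator. Clear
denominators, and consider all holomorphic matrices $g$ that are
invertible on the boundary circle. The infinitesimal action $a\mapsto ag$
is Fredholm, hence so is $a\mapsto ag-g\vp(a)$. Take finite dimensional
submanifolds transversal to both actions. Their intersections with $LG_l$
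form a submersive atlas of the bounded part of $\Sht_l$. This atlas is
also submersive over $U_l\backslash LG_l$. In particular, $p^*$ commutes
with direct images under open inclusions.

Let $\Sht^{(m)}$ be the quotient of $LG^{m+1}$ by the action
$g_i\mapsto u_ig_iu_{i+1}^{-1}$ of $U^{m+1}$, where $u_{m+1}=\vp(u_0)$. It
classifies a meromorphic equation together with $m+1$ reductions to $U$.
Forgetting a reduction is proper on bounded parts and commutes with $\pi$.
For $m=1$ these maps are
$$
d_1(g_0,g_1)\,=\,g_0g_1\, ,\qquad d_0(g_0,g_1)\,=\,g_1\vp(g_0)\, .
$$
Since $U$ is contractible, pullback embeds $\cH^{\otimes(m+1)}$ fully
faithfully in the sheaves on $\Sht^{(m)}$. We omit this pullback from the
notation. By proper base change, it takes the faces of the cyclic bar
construction to the direct images under the forgetful maps. This is the
usual comparison of a cyclic bar construction with a \v{C}ech nerve
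\cite[\S~8]{Zh}. The functors $\pi_!$ therefore assemble into a functor
$$
\Phi\,:\,\cT\,\longrightarrow\,\Shv(\Bun)\, ,\qquad
\Phi\ch(A)\,=\,\pi_!A\, ,
$$
that preserves colimits. Let $\Phi_\cN$ be its composition with the left
adjoint to the inclusion of $\Shv_\cN(\Bun)$. The right adjoint of
$\Phi_\cN$ is the restriction of $\Phi^R$, and we denote it by
$$
\Psi\,:\,\Shv_\cN(\Bun)\,\longrightarrow\,\cT\, .
$$

Let $d_{0,c}$ and $d_{1,c}$ be the restrictions of $d_0$ and $d_1$ to the
locus where $g_0$ and $g_0^{-1}$ have poles of order at most $c$.

\begin{lemma}\label{homs}
For $A'\in\cH$ with bounded support, $\ch^R\ch(A')$ is the colimit of
objects $A'_c\in\cH$ with the following property. For every sheaf $A$ on a
bounded part of $\Sht$ that is invariant under left and right
multiplication by $I^0$,
$$
\Hom(A,A'_c)\,=\,\Hom(A,\ (d_{0,c})_*d_{1,c}^!A')\, .
$$
\end{lemma}

\begin{proof}
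The groups involved are contractible. So we may compute on a finite
dimensional quotient of a bounded part of $LG\times LG$. The sheaf
$d_{1,c}^!A'$ is $A'(g_0g_1)$ tensored with the dualizing complex of the
bounded part of $LG/U$ containing $g_0$. It is invariant under $I^0$
acting on the left of $g_0$, on the right of $g_1$, and diagonally between
them. It is locally constant along $T$ acting in the first two ways.

Let $D_c$ be its $*$--average for $I^0$ acting on the left of $g_1$. By
smooth base change, $D_c$ retains all these properties. So it is locally
constant on products of double cosets, that is, $D_c\in\cH\otimes\cH$.
Averaging does not change the maps from a sheaf that is invariant under
$I^0$ on the left of $g_1$. Applied to objects of $\cH\otimes\cH$, this
gives $d_1^RA'=\varinjlim D_c$. Applied to $d_0^*A$, it gives the required
formula for $A'_c=d_0D_c$. Now use eqn. \eqref{monad}.
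\end{proof}

By construction, the map from $\Hom(\ch A,\ch A')$ to
$\Hom(\pi_!A,\pi_!A')$ given by $\Phi$ is induced by the adjunction maps
\begin{equation}\label{BC}
(d_{0,c})_*d_{1,c}^!A'\,\longrightarrow\,\pi^!\pi_!A'\, .
\end{equation}

\begin{proposition}\label{hecke}
There are isomorphisms $\Phi_\cN Z_V\to H_V\Phi_\cN$. The adjoint maps
$Z_V\Psi\to\Psi H_V$ are also isomorphisms.
\end{proposition}

\begin{proof}
Let $g\in LG_{l-1}$, and let $z_l>0$ with $z_l\geq z_{l-1}$. Near the
image of $z_l$, the bundle $\pi(g)$ is identified with the trivial bundle
near $z_l$. A modification there is given by a matrix $\gamma$ that is
singular only at $z_l$ and has germ in $U$. The modified bundle is
$\pi(\gamma g\vp(\gamma)^{-1})$. The singularity of $\vp(\gamma)$ is at
$z_l/q$, so $\vp(\gamma)\in U_l$. Hence $\gamma g\vp(\gamma)^{-1}$ and
$\gamma g$ have the same image in $\Hk_l$. Conversely, the pair $(g,\gamma)$
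is recovered from $\gamma g\vp(\gamma)^{-1}$ and $\gamma$.

Thus the convolution that defines $h_V$, pulled back to $\Sht_l$, is also
the pullback of the Hecke correspondence of $\Bun$. Define $h_V$ from
sheaves on $\Bun\times C_{l-1}$ to sheaves on $\Bun\times C_l$ by the same
recipe as before. Over $z_l>0$, base change gives $\pi_!h_V=h_V\pi_!$.
Adjunction for the open inclusion extends this to a map
\begin{equation}\label{oplax}
\pi_!h_V\,\longrightarrow\,h_V\pi_!\, .
\end{equation}
The same construction applies with $m+1$ reductions at $0$, and it is
functorial for the proper maps that forget them. So it passes to $\cT$. By
Lemma \ref{lisse}, $h_V(F)=H_V(F)\boxtimes\C$ for nilpotent $F$. Compose
eqn. \eqref{oplax} with $\Phi\to\Phi_\cN$, and restrict to $z=0$. We get a
map $\Phi Z_V\to H_V\Phi_\cN$, and hence a map
$$
a_V\,:\,\Phi_\cN Z_V\,\longrightarrow\,H_V\Phi_\cN\, .
$$

This map is natural in $V$, and it is the identity for the trivial
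representation. Restrict $\pi_!h_{V'}h_V\to h_{V'}h_V\pi_!$ to the two
sides of $C_2$. This shows that $a_{V'\otimes V}$ is the composition of
$a_{V'}$ and $a_V$, under the isomorphism in eqn. \eqref{fusion}.

Although $\pi$ is not proper, duality in $\Rep(G)$ now forces $a_V$ to be
invertible. Coevaluation, $a_{V^*}$ and evaluation give a map
$$
H_V\Phi_\cN\,\to\,H_V\Phi_\cN Z_{V^*}Z_V\,\to\,H_VH_{V^*}\Phi_\cN Z_V
\,\to\,\Phi_\cN Z_V\, .
$$
Its two compositions with $a_V$ are given by coevaluation followed by
evaluation, on $H_V$ and on $Z_V$ respectively. These are isomorphisms; for
$Z_V$ it is enough to check this on the objects $\ch(A)$, where it holds
already in $\cH$. The adjoint maps $Z_V\Psi\to\Psi H_V$ are likewise
natural and multiplicative in $V$, so the same argument applies to them.
\end{proof}

\section{Vector bundles with given slopes}\label{sec6}

Fix a graded datum $(e,\nu,b)$. By Proposition \ref{normal}(1), there is a
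map $\pi_M:\cS\to\Bun^\nu_M$. The next proposition is a version in
families of the slope filtration of a $q$--difference equation \cite{Sa}.
Compare also \cite{GHKR}.

\begin{proposition}\label{slope}
There is an isomorphism over $\Bun$, compatible with leading terms,
$$
KbK/_\vp K\,\cong\,\cS\times_{\Bun^\nu_M}\Bun^\nu_Q\, .
$$
\end{proposition}

\begin{proof}
The operator $\Ad_b$ changes weights in position $(i,j)$ by
$\nu_i-\nu_j$. Hence $bK_+b^{-1}\subset K_+$ and $b^{-1}K_-b\subset K_-$.
From $K=K_+K_MK_-$ we get $KbK=K_+K_MbK_-$. Let $\kappa>0$ be a lower
bound for the nonzero numbers $|\nu_i-\nu_j|$. For a matrix with
homogeneous components $a_\delta$, put
$\|a\|_\rho=\sum|a_\delta|\rho^\delta$. All estimates below are locally
uniform in families.

Let $g=u_0mv$, with $u_0\in K_+$, $m\in K_Mb$ and $v\in K_-$. For
$u\in K_+$, the matrix $u^{-1}g\vp(u)$ lies in $K_MbK_-$ if and only if
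$$
u\,=\,u_0\cdot\Ad_m\big((v\vp(u))_+\big)\, ,
$$
where the subscript denotes the $K_+$--component. As $\rho\to0$, the
matrices $u_0$ and $v$ tend to $1$ in norm, and $\vp$ stays bounded. On
the Lie algebra of $K_+$, the operator $\Ad_m$ has norm $O(\rho^\kappa)$.
So the right side is a contraction of a fixed small ball around $1$. There
is thus a unique solution, and it depends continuously on $g$. Hence
$$
KbK/_\vp K\,=\,K_MbK_-/_\vp K_MK_-\, .
$$

It remains to compare this stack with $\Bun^\nu_Q$ over a given
$m\in K_Mb$. Filter $N^-$ by a central series with quotients $\mathfrak a$.
Let ${\mathfrak a}_0\subset{\mathfrak a}({\mathcal A})$ be the part of
weight $\geq0$. It suffices to show that the complex
$1-\Ad_m\vp:{\mathfrak a}_0\to\Ad_b{\mathfrak a}_0$ maps
quasi-isomorphically to the complex
$1-\Ad_m\vp:{\mathfrak a}({\mathcal A})\to{\mathfrak a}({\mathcal A})$.
On the quotient complex, $\Ad_m\vp$ is bijective. Its inverse induces an
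operator of norm $O(\rho^\kappa)$ on the space
${\mathfrak a}({\mathcal A})/{\mathfrak a}_0$ of principal parts, because
$\vp^{-1}$ is bounded in negative weights. The geometric series therefore
converges for all small $\rho$, and it inverts the differential.
\end{proof}

Put $B_L=L\cap I$ and $N_L=L\cap I^0$. Objects $A$ of $\cH$ extended by
zero from $KbK$ are the same as sheaves on $Lb$ that are locally constant
on the $B_L\times B_L$--orbits. Call such sheaves \textit{monodromic}. Let
$\overline A$ be the direct image of $A$ under the proper map
$Lb/_\vp(L\cap U)\to Y$. For a sheaf $F$ on $\Bun$, put
$$
\Res F\,=\,r_*\pi_M^!F_\nu\, .
$$
Proposition \ref{slope} and base change give
\begin{equation}\label{adj}
\Hom(\Phi\ch(A),\,F)\,=\,\Hom(\overline A,\,\Res F)\, .
\end{equation}
We identify covectors of $Lb$ with elements of ${\mathfrak m}_0$, by
pairing them with $dy\,y^{-1}$ as in eqn. \eqref{pair}.

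\begin{lemma}\label{res}
Over $Y^\circ$, the map $r$ is an isomorphism and $\pi_M$ is \'etale. If
$F$ is nilpotent, then $\Res F$ is nilpotent on all of $Y$.
\end{lemma}

\begin{proof}
Let $W_0\subset Lb$ be open and relatively compact. Choose $c$ such that,
for $y\in W_0$ and $\delta>c$, the operator $\Ad_y\vp$ on
${\mathfrak m}_\delta$ and its inverse on ${\mathfrak m}_{-\delta}$ have
norm less than $1/2$. Put
$W_\pm=\bigoplus_{0<\pm\delta\leq c}{\mathfrak m}_\delta$. Let
$K_M^{>c}\subset K_M$ consist of the matrices congruent to $1$ in weights
$\leq c$.

Suppose that $g,g'\in K_Mb$ have leading term in $W_0$, and that
$g'g^{-1}\in K_M^{>c}$. The equation $h=g'\vp(h)g^{-1}$ has a unique
solution in $K_M^{>c}$, since its right side is a contraction for small
$\rho$. So $\cS\times_YW_0$ is the quotient of $W_0\times W_+$ by the
unipotent Lie group $K_M^{>0}/K_M^{>c}$. If $y$ is non-resonant, this
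group acts simply transitively on $W_+$. In that case $\pi_M$ also
induces isomorphisms on endomorphisms and on deformations. This proves
the first statement.

Consider the map
$$
\chi(y,a_-,a_+)\,=\,E_{\exp(a_-)\exp(a_+)y}
$$
from $W_0\times W_-\times W_+$ to $M$--bundles. Near $W_0$ it is a
submersion to $\Bun^\nu_M$. The flow in eqn. \eqref{flow} multiplies
${\mathfrak m}_\delta$ by $\lambda^\delta$, so the same is true on an
invariant neighborhood of $W_0$. By Lemma \ref{conn}, the generating
vector field has zero deformation class at every point of that
neighborhood. Hence $\chi^*F_\nu$ is locally constant along the flow.

On $W_0$, the sheaf $\Res F$ is $\pr_*i^!\chi^*F_\nu$, up to a shift and
an orientation sheaf. Let $(y;\eta)$ be in its singular support. By Lemmas
\ref{hyp} and \ref{strata}(1), the covector $(\eta,0,0)$ comes from a
nilpotent endomorphism $\theta$ of the $M$--bundle $E_y$. The weights of
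$\theta$ lie in $[-c,c]$, and $\theta$ pairs to zero with $W_\pm$. So
$\theta$ has weight zero, and $\eta=\theta$ is nilpotent.
\end{proof}

The next argument is that of Mirkovi\'c and Vilonen \cite{MV}, applied to
twisted conjugation. For a sheaf $F$ on $Y$, let $\Av F$ be the
$*$--average of its pullback to $Lb$ for left multiplication by $N_L$. It
is equivariant for twisted conjugation by $B_L$. So it is invariant under
$N_L$ on both sides. For every sheaf $A$ on $Lb/_\vp(L\cap U)$ with this
invariance, we have, up to a fixed shift,
\begin{equation}\label{av}
\Hom(\overline A,F)\,=\,\Hom(A,\Av F)\, .
\end{equation}

\begin{lemma}\label{MV}
Let $F$ be a sheaf on $Y$.
\begin{enumerate}
\item $F$ is nilpotent if and only if $\Av F$ is monodromic.
\item If $F$ is nilpotent, and $\Hom(\overline A,F)=0$ for all monodromic
$A$, then $F=0$.
\item For a compact monodromic $A$, the functor $\Hom(\overline A,-)$
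preserves colimits of nilpotent sheaves.
\end{enumerate}
\end{lemma}

\begin{proof}
The direct image of $\Av F$ under the proper map $Lb/_\vp B_L\to Y$ is the
convolution of $F$ with the Springer sheaf of the unipotent variety of
$L$. The Springer sheaf has a shifted skyscraper at $1$ as a summand. So a
shift of $F$ is a summand of this direct image. If $\Av F$ is monodromic,
its covectors lie in the Lie algebra of $N_L$. It follows that $F$ is
nilpotent.

Conversely, let $F$ be nilpotent. Exhaust $N_L$ by closed balls. Then
\cite[Proposition 5.4.4 and Corollary 6.4.5]{KS} show that $\Ss(\Av F)$
lies in the closure of the union of the left translates of $\Ss(F)$. So it
is nilpotent. By $N_L$--invariance it lies in the Lie algebra of $B_L$,
and hence in that of $N_L$. Therefore $\Av F$ is locally constant along
left multiplication by $B_L$. By equivariance, it is monodromic.

For (2), take $A=\Av F$ in eqn. \eqref{av}. This gives $\Av F=0$, and so
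$F=0$. For (3), the first paragraph shows that all nilpotent sheaves are
locally constant on the strata of one finite semialgebraic stratification.
On such sheaves $\Av$ preserves colimits.
\end{proof}

\begin{corollary}\label{cons}
If $F\in\Shv_\cN(\Bun)$ and $\Psi F=0$, then $F=0$.
\end{corollary}

\begin{proof}
By eqn. \eqref{adj} and Lemmas \ref{res} and \ref{MV}(2), we have
$\Res F=0$ for every graded datum. By Lemma \ref{res} and Proposition
\ref{normal}(2), each $F_\nu$ then vanishes near every point with
polystable blocks. A semistable bundle degenerates to a polystable one, so
$F_\nu=0$. Every bundle is a direct sum of semistable bundles, so all
stalks of $F$ vanish.
\end{proof}

\section{Bundles of degree zero and the equivalence}\label{sec7}

We now take the graded datum $(0,0,1)$. Thus $Y=G/_\vp G$ and
$\cS=K_0/_\vp K_0$, and we write $\pi$ for $\pi_M$. The image of the
\'etale map $Y^\circ\to\Bun$ is open, and it contains all polystable
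bundles of degree zero. So it is the whole semistable locus of degree
zero.

\begin{lemma}\label{dense}
A nilpotent sheaf on $Y$ that vanishes on $Y^\circ$ is zero.
\end{lemma}

\begin{proof}
In weight $k$, the square of $\Ad_y\vp$ is $q^{2k}\Ad_{y\overline y}$. So
$y$ is non-resonant if no ratio of eigenvalues of $y\overline y$ has
modulus $q^{2k}$ with $k\neq0$. Given $y_0$, group the eigenvalues of
$y_0\overline{y_0}$ by modulus. For $y$ near $y_0$, let $\epsilon_j(y)$ be
the spectral projectors of $y\overline y$ for these groups. The flow
$y\mapsto\exp(\sum t_j\epsilon_j(y))\,y$, with real $t_j$, multiplies the
$j$--th group by $\exp(2t_j)$.

A covector $\theta$ of $Y$ at $y$ commutes with $y\overline y$. If it is
nilpotent, then $\tr(\theta\epsilon_j(y))=0$. So a nilpotent sheaf is
locally constant along the flow. For small generic $t_j$, the flow takes
$y_0$ into $Y^\circ$.
\end{proof}

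\begin{proposition}\label{zero}
Let $A'\in\cH_f$. Then $F=\Phi\ch(A')$ is nilpotent, and the unit map
$\ch(A')\to\Psi F$ is an isomorphism.
\end{proposition}

\begin{proof}
We have $F=\pi_!r^*\overline{A'}$, so $F$ vanishes outside the semistable
locus of degree zero.

An isomorphism $h$ from $E_g$ to $E_{g'}$, with $g,g'\in K_0$, satisfies
$\vp(h)=g'^{-1}hg$. Hence $|h(q\overline w)|\leq C|h(w)|$ near $0$, for
some constant $C$. So $h$ is meromorphic, with a pole whose order is
locally bounded in families. Let $\cS_c\subset\cS\times_{\Bun}\cS$ be the
closed substack where $h$ and $h^{-1}$ have poles of order at most $c$.
Its projections $d_{0,c}$ and $d_{1,c}$ to $\cS$ are proper. The
interiors of the $\cS_c$ cover $\cS\times_{\Bun}\cS$. Put
$$
F_c\,=\,r_*(d_{0,c})_*d_{1,c}^!\,r^*\overline{A'}\, .
$$
The maps in eqn. \eqref{BC} give a map
\begin{equation}\label{compare}
\varinjlim F_c\,\longrightarrow\,\Res F\, .
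\end{equation}

By proper base change and Lemma \ref{homs}, we have
$\Hom(\overline A,F_c)=\Hom(A,A'_c)$ for every $A$ as in eqn. \eqref{av}.
So $\Av F_c$ is, up to a shift, the $!$--restriction of $A'_c$ to $K_0$.
In particular it is monodromic. By Lemma \ref{MV}(1), $F_c$ is nilpotent.

Over $Y^\circ$, the map $r$ is an isomorphism and $\pi^!=\pi^*$. By base
change, the right side of eqn. \eqref{compare} is there
$d_{0!}d_1^*r^*\overline{A'}$, computed on $Y^\circ\times_{\Bun}\cS$. On
this stack $d_1$ is \'etale. So $F_c$ is the same direct image, taken with
supports in $\cS_c$. As the interiors of the $\cS_c$ form a cover, eqn.
\eqref{compare} is an isomorphism over $Y^\circ$.

It follows that $F$ is nilpotent on the semistable locus. By Lemma
\ref{strata}(2), $F$ is nilpotent. By Lemma \ref{res}, so is $\Res F$.
Lemma \ref{dense}, applied to the cone, now shows that eqn.
\eqref{compare} is an isomorphism on $Y$. For compact $A\in\cH_f$, Lemmas
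\ref{homs} and \ref{MV}(3) and eqn. \eqref{adj} give
$$
\Hom(\ch A,\ch A')\,=\,\varinjlim\Hom(\overline A,F_c)\,=\,
\Hom(\overline A,\Res F)\,=\,\Hom(\Phi\ch A,F)\, .
$$

By Lemma \ref{HN}, it remains to compare the two outer terms for
$A=\Delta_b$, where $(e,\nu,b)$ is a graded datum with $\nu\neq0$. We show
that both vanish. For the last term this follows from eqn. \eqref{adj},
because $F_\nu=0$. For the first, use Lemma \ref{homs}. The sheaf
$(d_{0,c})_*d^!_{1,c}A'$ is supported on a closed set of matrices $g$ for
which $g\vp$ maps some lattice onto itself. Every subquotient of such a
meromorphic equation has a lattice of this kind, and hence has degree
zero. By Proposition \ref{slope}, an equation in $KbK$ has subquotients of
slopes $\nu_i$. So this closed set does not meet the double coset from
which $\Delta_b$ is extended by zero.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a Klein bottle, and let $n\geq1$. The functor $\Psi$ is an
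equivalence. Consequently,
$$
\Shv_\cN(\Bun_n)\,\simeq\,\cT\,\simeq\,\IndCoh_\cN(\Loc_n)\, ,
$$
and the Hecke functor $H_V$ corresponds to the tensor product with $V$.
\end{theorem}

\begin{proof}
By Proposition \ref{generation}, the objects $Z_V\ch(A)$, with $A\in\cH_f$
compact, are compact generators of $\cT$. For nilpotent $F$, Proposition
\ref{hecke} and eqn. \eqref{adj} give
$$
\Hom(Z_V\ch(A),\,\Psi F)\,=\,\Hom(\overline A,\,\Res H_{V^*}F)\, .
$$
The functor $\Res$ preserves colimits of nilpotent sheaves. This is clear
over $Y^\circ$, and it follows on $Y$ from Lemmas \ref{res} and
\ref{dense}. With Lemma \ref{MV}(3), we conclude that $\Psi$ preserves
colimits.

By Proposition \ref{zero}, the unit ${\rm Id}\to\Psi\Phi_\cN$ is an
isomorphism on $\ch(\cH_f)$. By Proposition \ref{hecke}, the objects on
which it is an isomorphism are preserved by every $Z_V$. They are also
closed under colimits. So the unit is an isomorphism on all of $\cT$, and
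$\Phi_\cN$ is fully faithful. Its right adjoint $\Psi$ is conservative by
Corollary \ref{cons}. Hence both are equivalences. The remaining
assertions follow from Propositions \ref{spectral} and \ref{hecke}.
\end{proof}

Combining the theorem with Propositions \ref{generation} and \ref{zero},
we obtain:

\begin{corollary}\label{last}
Up to equivalence, the category $\Shv_\cN(\Bun_n)$ is the same for all
Klein bottles. It is compactly generated by Hecke transforms of nilpotent
sheaves that vanish outside the semistable bundles of degree zero.
\end{corollary}

\begin{thebibliography}{GHKR}

\bibitem[AG]{AG} D. Arinkin and D. Gaitsgory, Singular support of coherent
sheaves and the geometric Langlands conjecture, Selecta Math. 21 (2015).

\bibitem[At1]{At1} M. F. Atiyah, Complex analytic connections in fibre
bundles, Trans. Amer. Math. Soc. 85 (1957).

\bibitem[At2]{At2} M. F. Atiyah, Vector bundles over an elliptic curve,
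Proc. London Math. Soc. 7 (1957).

\bibitem[BG]{BG} V. Baranovsky and V. Ginzburg, Conjugacy classes in loop
groups and $G$-bundles on elliptic curves, Int. Math. Res. Not. (1996).

\bibitem[BCHN]{BCHN} D. Ben-Zvi, H. Chen, D. Helm and D. Nadler, Coherent
Springer theory and the categorical Deligne--Langlands correspondence,
arXiv:2010.02321.

\bibitem[BN]{BN} D. Ben-Zvi and D. Nadler, Betti geometric Langlands,
arXiv:1606.08523.

\bibitem[BNP]{BNP} D. Ben-Zvi, D. Nadler and A. Preygel, A spectral
incarnation of affine character sheaves, arXiv:1312.7163.

\bibitem[BB]{BB} U. N. Bhosle and I. Biswas, Stable real algebraic vector
bundles over a Klein bottle, arXiv:0705.4515.

\bibitem[BHH]{BHH} I. Biswas, J. Huisman and J. Hurtubise, The moduli
space of stable vector bundles over a real algebraic curve,
arXiv:0901.3071.

\bibitem[Ch]{Ch} T.-H. Chen, Geometric Langlands on the twistor
${\mathbb P}^1$ and relative derived Satake, arXiv:2612.00877.

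\bibitem[DT1]{DT1} G. Dhillon and J. Taylor, The universal monodromic
Arkhipov--Bezrukavnikov equivalence, arXiv:2501.14156.

\bibitem[DT2]{DT2} G. Dhillon and J. Taylor, Tame local Betti Langlands,
arXiv:2501.14157.

\bibitem[FS]{FS} L. Fargues and P. Scholze, Geometrization of the local
Langlands correspondence, arXiv:2102.13459.

\bibitem[Ga]{Ga} D. Gaitsgory, Construction of central elements in the
affine Hecke algebra via nearby cycles, Invent. Math. 144 (2001);
Appendix: braiding compatibilities, Adv. Stud. Pure Math. 40 (2004).

\bibitem[GR]{GR} D. Gaitsgory, S. Raskin et al., Proof of the geometric
Langlands conjecture I--V, preprints (2024).

\bibitem[GHKR]{GHKR} U. G\"ortz, T. Haines, R. Kottwitz and D. Reuman,
Affine Deligne--Lusztig varieties in affine flag varieties, Compos. Math.
146 (2010).

\bibitem[HN]{HN} X. He and S. Nie, Minimal length elements of extended
affine Coxeter groups, II, arXiv:1112.0824.

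\bibitem[HM]{HM} C. Heyer and L. Mann, 6-functor formalisms and smooth
representations, arXiv:2410.13038.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \textit{Sheaves on
manifolds}, Springer, 1990.

\bibitem[LN]{LN} P. Li and D. Nadler, Uniformization of semistable bundles
on elliptic curves, Adv. Math. 380 (2021).

\bibitem[LNY]{LNY} P. Li, D. Nadler and Z. Yun, Functions on the commuting
stack via Langlands duality, Ann. of Math. 200 (2024).

\bibitem[LP]{LP} J. Liu and J. Pollitz, Classifying thick subcategories
over a Koszul complex via the curved BGG correspondence, arXiv:2502.13806.

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, Characteristic varieties of
character sheaves, Invent. Math. 93 (1988).

\bibitem[NY1]{NY1} D. Nadler and Z. Yun, Spectral action in Betti
geometric Langlands, Israel J. Math. 232 (2019).

\bibitem[NY2]{NY2} D. Nadler and Z. Yun, Automorphic gluing functor in
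Betti geometric Langlands, preprint (2021).

\bibitem[RS]{RS} M. Robalo and P. Schapira, A lemma for microlocal sheaf
theory in the $\infty$-categorical setting, Publ. Res. Inst. Math. Sci. 54
(2018).

\bibitem[Sa]{Sa} J. Sauloy, La filtration canonique par les pentes d'un
module aux $q$-diff\'erences et le gradu\'e associ\'e, Ann. Inst. Fourier
54 (2004).

\bibitem[T1]{T1} J. Taylor, Universal monodromic tilting sheaves,
arXiv:2305.03033.

\bibitem[T2]{T2} J. Taylor, The tilting property of Whittaker averaged
central sheaves, arXiv:2606.25387.

\bibitem[Zh]{Zh} X. Zhu, Tame categorical local Langlands correspondence,
arXiv:2504.07482.

\end{thebibliography}

\end{document}
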